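# The strong Scott conjecture: sharp rate, second term, and critical coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a pointwise two-term expansion of the ground state density near a nucleus of a large non-relativistic atom or molecule. It holds from the nucleus itself out to the Thomas–Fermi scale, and it shows that the exact rate in the strong Scott conjecture is $Z^{-2/3}$. For the relativistic (Chandrasekhar) model we prove the rate $Z^{-2/3+\kappa}$ in $L^1$, up to and including the critical coupling $2/\pi$.

## 1. Introduction

### Setting

Consider electrons with $q$ spin states and $M$ fixed nuclei, in units $\hbar=2m=e=1$. One nucleus has charge $Z$ and sits at the origin. We measure lengths in units of $Z^{-1}$ and energies in units of $Z^2$. The Hamiltonian on $\mathcal H_n=\bigwedge^nL^2(\mathbb R^3;\mathbb C^q)$ is
$$H_n=\sum_{j=1}^nh^V_j+\frac1Z\sum_{i<j}\frac1{|x_i-x_j|},\qquad h^V=T-V,\qquad V(x)=\sum_{m=1}^M\frac{z_m}{|x-y_m|},$$
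with $z_1=1$ and $y_1=0$. The kinetic energy is either $T=p^2=-\Delta$ or
$$T=T_\beta=\big(\beta^{-2}p^2+\tfrac14\beta^{-4}\big)^{1/2}-\tfrac12\beta^{-2},\qquad \beta\max_m z_m\le 2/\pi ,$$
where $\beta$ is $Z$ divided by the speed of light. Here $h^V$ is the Friedrichs extension and $H_n$ is a form sum. Let $E_n=\inf\operatorname{spec}H_n$. As usual, $E_n\le E_{n-1}\le0$.

Put $\varepsilon=Z^{-2/3}$. Fix $A,b>0$ and assume
$$A^{-1}\le z_m\le A,\qquad A^{-1}Z\le N\le AZ,\qquad |y_m-y_{m'}|\ge16b/\varepsilon\quad(m\ne m').$$
For atoms, $b$ is arbitrary. Constants may depend on $A,b,M,q$, and $Z$ is always sufficiently large.

Let $\rho$ be the spin-summed density of any normalized ground state of $H_N$. The unscaled density is $Z^3\rho(Zx)$. The spinless hydrogenic density is
$$\rho^H(x)=\mathbf 1(T-|\cdot|^{-1}<0)(x,x).$$
We write $\langle x\rangle=(1+|x|^2)^{1/2}$ and $B_r=\{|x|\le r\}$.

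### Previous results

Lieb [3] conjectured that $\rho\to q\rho^H$; see the review [9].

- For $T=-\Delta$, Iantchenko, Lieb and Siedentop [4] proved convergence after integration over a sphere of fixed positive radius, without a rate. Iantchenko [5] treated intermediate scales. At the nucleus, upper bounds of the right order were known [6].
- Frank, Merz, Siedentop and Simon [7] proved weak convergence for neutral Chandrasekhar atoms with $\beta<2/\pi$, without a rate. Frank and Merz [8] recently obtained sharp bounds on $\rho^H$, and they raise the extension of [7] to $\beta=2/\pi$.
- The only rate I know of is stated by Ivrii [1, Theorem 1.3], for both models. On balls it reads
$$\int_{B_r}|\rho-q\rho^H|\le CZ^{\kappa}\big(Z^{-1/6-\delta_0}r^{5/4}+Z^{-1}r^3\big),\qquad 1\le r\le Z^{1/2-\kappa},\tag{1.1}$$
where $\kappa>0$ is arbitrary and $\delta_0\ge0$ is small and unspecified.

### New results

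Let $\varrho$ be the Thomas–Fermi density and $-\mu\le0$ the chemical potential [3]. In our units,
$$\varrho=\frac q{6\pi^2}(V-U-\mu)_+^{3/2},\qquad U=Z^{-1}\varrho*|x|^{-1},\qquad \int\varrho\le N,$$
with $\int\varrho=N$ if $\mu>0$. With the Bessel functions $J_0,J_1$, define
$$\tau=\mu+U(0)-\sum_{m\ge2}\frac{z_m}{|y_m|},\qquad \sigma(x)=\frac{J_0(2\sqrt{|x|})^2+J_1(2\sqrt{|x|})^2}{4\pi}\asymp\langle x\rangle^{-1/2}.$$
We shall see that $|\tau|\le C\varepsilon$.

**Theorem 1.** Let $T=-\Delta$ and $\eta_x=Z^{-3/4}+Z^{-1}|x|^{1/2}$. For every $|x|\le bZ^{2/3}$,
$$\big|\rho(x)-q\rho^H(x)+q\tau\sigma(x)\big|\le C\langle x\rangle^{-1/2}\,\eta_x\log\Big(2+\frac1{\langle x\rangle\eta_x}\Big).$$

**Corollary 2.** Let $T=-\Delta$.

(a) For $|x|\le bZ^{2/3}$ we have $|\rho(x)-q\rho^H(x)|\le CZ^{-2/3}\langle x\rangle^{-1/2}$.

(b) This is sharp. For atoms and $|x|\le cZ^{2/3}$ we have $q\rho^H(x)-\rho(x)\ge cZ^{-2/3}\langle x\rangle^{-1/2}$.

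(c) At the nucleus, $\rho(0)=\frac q{8\pi}\big(\zeta(3)-2\tau\big)+O(Z^{-3/4}\log Z)$.

For a neutral atom with $q=2$, one has $2\tau\approx1.794\,Z^{-2/3}$. This is the correction predicted by the statistical theory of Englert and Schwinger [10].

**Theorem 3.** Let $T=T_\beta$ with $\beta\ge\beta_0>0$ and $\beta\max_m z_m\le2/\pi$. For every $\kappa>0$ and $1\le r\le bZ^{2/3}$,
$$\int_{B_r}|\rho-q\rho^H|\le C_{\kappa,\beta_0}\,Z^{-2/3+\kappa}\,r^{5/2}.$$

Compared with (1.1), the exponent at $r\asymp1$ improves from about $1/6$ to $2/3$ in both models, and the range grows to $r\asymp Z^{2/3}$. For $T=-\Delta$ the estimate is also pointwise and identifies the next term.

Corollary 2(b) also shows that (1.1) cannot hold in its whole stated range. At $r=Z^{9/20}$ the left side is of order $Z^{11/24}$, while the right side is $O(Z^{19/48+\kappa})$. The shift $\tau$ changes which levels are occupied, so it cannot be discarded as in [1, Remark 4.3].

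I do not claim that the remainder in Theorem 1 is optimal, or that Theorem 3 is uniform as $\beta\to0$.

### Method

The proofs in [1, 4, 7] add a test potential and differentiate the energy. We use instead the map $f\mapsto(a(f)\Psi,a^*(f)\Psi)$, which underlies the Källén–Lehmann representation. It is an isometry, and it nearly intertwines a one-body operator with the energies for removing and adding an electron. Consequently the density is a one-body spectral function, up to a small uncertainty in the Fermi level.

We use the Hardy and Lieb–Thirring inequalities and IMS localization freely. The other substantial inputs are the published results (4.3), (5.1) and (6.2). Theorem 3 uses no energy asymptotics.

## 2. A comparison lemma

**Lemma 4.** Let $h,L$ be self-adjoint operators on two Hilbert spaces, and let $\mathcal J$ be an isometry from the first space to the second. Let $0<\eta\le\Lambda$. Let $\Pi$ be an orthogonal projection commuting with $L$, with $L\le\eta$ on $\operatorname{ran}\Pi$ and $L\ge-\eta$ on $\ker\Pi$. Put
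$$P=\mathbf 1(h<0),\qquad \mathcal R=L\mathcal J-\mathcal Jh,\qquad g(t)=|t|^{-1/2}(\Lambda+|t|)^{1/4}.$$
Suppose that a vector $f$ and $\psi_t=(h-it)^{-1}f$ satisfy, for $|t|\ge\eta$,
$$\mathcal J\psi_t\in D(L),\qquad\|Pf\|\le\Lambda^{3/4},\qquad\|\psi_t\|\le g(t),\qquad\|\mathcal R\psi_t\|\le\eta g(t).$$
Then
$$\big|\|\Pi\mathcal Jf\|^2-\|Pf\|^2\big|\le C\mathcal E,\qquad \mathcal E:=\eta\Lambda^{1/2}\log(2\Lambda/\eta).$$

*Proof.* Put $\xi=\mathcal Jf$. The identity
$$(L-it)^{-1}\xi=\mathcal J\psi_t-(L-it)^{-1}\mathcal R\psi_t$$
gives $\|(L-it)^{-1}\xi\|\le2g(t)$. With symmetric integration, let
$$\vartheta(e)=\frac12-\frac1\pi\arctan\frac e\eta=\frac12-\frac1{2\pi}\int_{|t|>\eta}\frac{dt}{e-it}.$$
Then
$$X:=\vartheta(L)\xi-\mathcal J\vartheta(h)f=\frac1{2\pi}\int_{|t|>\eta}(L-it)^{-1}\mathcal R\psi_t\,dt,\qquad\|X\|\le C\eta^{1/2}\Lambda^{1/4}.$$
We have $|\Pi-\vartheta(L)|\le C\eta|L-i\eta|^{-1}$, and likewise for $P$ and $h$. So the vectors $(\Pi-\vartheta(L))\xi$ and $(P-\vartheta(h))f$ obey the same bound as $X$.

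Hence $\xi'=\Pi\xi$ and $\xi'=\vartheta(L)\xi$ both have norm at most $C\Lambda^{3/4}$, and both satisfy
$$\|(L\pm it)^{-1}\xi'\|\le Cg_1(t),\qquad g_1(t):=\min\{g(t),\Lambda^{3/4}/|t|\}.$$
Splitting the integral at $t=\Lambda$ shows that $\eta\int_\eta^\infty gg_1\,dt\le C\mathcal E$. Therefore
$$\big|\|\vartheta(L)\xi\|^2-\|\vartheta(h)f\|^2\big|\le2|\langle\vartheta(L)\xi,X\rangle|+\|X\|^2\le C\mathcal E.$$
Finally, the spectral theorem on $\operatorname{ran}\Pi$ and on $\ker\Pi$ gives
$$|\Pi-\vartheta(L)^2|\le\frac{C\eta^2}{L^2+\eta^2}+C\eta\,\Pi\int_\eta^\infty\frac{dt}{L^2+t^2}.$$
Thus $|\|\Pi\xi\|^2-\|\vartheta(L)\xi\|^2|\le C\mathcal E$. The same argument applies to $P,h,f$. ∎

## 3. Adding and removing an electron

In this section the pair interaction $v\ge0$ is either $Z^{-1}|x|^{-1}$, with $T=-\Delta$, or a bounded even function. Let $n\in\{N-1,N,N+1\}$.

Call a normalized $\Psi\in D(H_n)$ an *almost ground state* if $\|(H_n-E_n)\Psi\|\le Z^{-2}$. Such vectors always exist. Let $\rho$ and $0\le\gamma\le1$ be the density and the one-particle density matrix of $\Psi$. Put
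$$u(x)=a_x\Psi=\sqrt n\,\Psi(x,\cdot)\in\mathcal H_{n-1},\qquad K=H_{n-1}-E_n\ge0,\qquad I_n=E_{n-1}-E_n.$$
Spin is included in $x$ where appropriate.

In both models we will verify that
$$\sum_{j=1}^kh^V_j\ge c\sum_{j=1}^k\omega(p_j)-CZ^{1/3}\quad\text{on }\mathcal H_k,\quad k\le N+1,\tag{3.1}$$
for a function $\omega\ge0$. Separating the first particle in $H_n$ and dropping its repulsion gives
$$nI_n\le\langle u,Ku\rangle\le nZ^{-2}-\operatorname{Tr}h^V\gamma.$$
Together with (3.1) and $E_n\le0$, this yields
$$\operatorname{Tr}\omega(p)\gamma+\langle u,Ku\rangle\le CZ^{1/3},\qquad0\le I_n\le C\varepsilon.\tag{3.2}$$

We also need a second-moment inequality. It uses the device of multiplying the Schrödinger equation by a one-body function, as in [14]. Let $Y\ge0$ be bounded, or have at most a Coulomb singularity if $T=-\Delta$. Put $S=\sum_jY(x_j)$. If $S\le a_1K+a_2$ on $\mathcal H_{n-1}$ with $a_1,a_2\ge0$, then
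$$\|S\Psi\|^2\le\int Y^2\rho+(a_1+a_2)\|S\Psi\|-a_1\operatorname{Re}\langle Yu,h^Vu\rangle.\tag{3.3}$$
Indeed, $\|S\Psi\|^2=\int Y^2\rho+\langle Yu,Su\rangle$ and $\int Y\rho\le\|S\Psi\|$. Dropping the first particle's repulsion again,
$$\langle Yu,Ku\rangle+\operatorname{Re}\langle Yu,h^Vu\rangle\le\operatorname{Re}\langle S\Psi,(H_n-E_n)\Psi\rangle\le\|S\Psi\|.$$
These three relations give (3.3).

Now let $U$ be any bounded real function and $\mu$ any real number. Define
$$\Phi(x)=\sum_jv(x-x_j)-U(x),\qquad\mathcal J_0f=(a(f)\Psi,\ a^*(f)\Psi),$$
$$L_0=(E_n+\mu-H_{n-1})\oplus(H_{n+1}-E_n+\mu).$$
By the anticommutation relations, $\mathcal J_0$ is a linear isometry into $\overline{\mathcal H_{n-1}}\oplus\mathcal H_{n+1}$. The bar denotes the conjugate Hilbert space.

**Lemma 5.** For $f\in D(h^V)$ we have $\mathcal J_0f\in D(L_0)$ and
$$\|L_0\mathcal J_0f-\mathcal J_0(h^V+U+\mu)f\|\le\alpha+\alpha'+Z^{-2}\|f\|,$$
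where
$$\alpha^2=\int|f(x)|^2\|\Phi(x)\Psi\|^2dx,\qquad\alpha'^2=\int|f|^2\,(v^2*\rho).$$

*Proof.* The domain statement holds because $D(H_k)=D(\sum_j h_j^V)$. Put $B=\int\overline{f(x)}\Phi(x)a_x\,dx$. Commuting the Hamiltonian with $a(f)$ and $a^*(f)$ shows that the vector to be estimated is
$$(B\Psi,\ B^*\Psi)+\big(-a(f)(H_n-E_n)\Psi,\ a^*(f)(H_n-E_n)\Psi\big).$$
The second vector has norm at most $Z^{-2}\|f\|$.

First let $v$ be bounded, and write $v_{xy}=v(x-y)$. The operators $\Phi(x)$ commute with each other, so
$$\|B^*\Psi\|^2=\alpha^2-\iint\overline{f(x)}f(y)\langle a_y\Phi(x)\Psi,a_x\Phi(y)\Psi\rangle,$$
$$\|B\Psi\|^2=\iint\overline{f(x)}f(y)\langle\Phi(x)a_y\Psi,\Phi(y)a_x\Psi\rangle.$$
Insert $\Phi(x)a_y=a_y\Phi(x)-v_{xy}a_y$ in the second formula and add. The double integrals that are quadratic in $\Phi$ cancel, leaving
$$\alpha^2-2\operatorname{Re}\int\overline{f(x)}\big\langle a(v(x-\cdot)f)\Phi(x)\Psi,u(x)\big\rangle dx+\iint v_{xy}^2\overline{f(x)}f(y)\langle u(y),u(x)\rangle.$$
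By $\|a(g)\|\le\|g\|$ and Cauchy–Schwarz, this is at most $\alpha^2+2\alpha\alpha'+\alpha'^2$.

The Coulomb case follows by truncating $v$, using Hardy's inequality and dominated convergence. ∎

## 4. The screening field and the Fermi level

In Sections 4 and 5, $T=-\Delta$, and $U,\mu$ are the Thomas–Fermi quantities. Inequality (3.1) holds with $\omega=p^2$: share half of the kinetic energy among the nuclei and sum the lowest $k$ hydrogen eigenvalues for each.

The Thomas–Fermi equation gives $\varrho\le C\sum_m|x-y_m|^{-3/2}$. Splitting the integral for $U$ at distance $1/\varepsilon$ gives $U\le C\varepsilon$. If $\mu>0$, then $N\le C\int(V-\mu)_+^{3/2}\le C\mu^{-3/2}$. Hence
$$0\le U,\mu\le C\varepsilon,\qquad|\tau|\le C\varepsilon.\tag{4.1}$$
Convolving the bound on $\varrho$ with $|x|^{-2}$ gives $|\nabla U|\le CZ^{-1}\sum_m|x-y_m|^{-1/2}$. Define $h^{TF}$ and $W$ by
$$h^{TF}=h^V+U+\mu=-\Delta-|x|^{-1}+\tau+W.$$
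Then $W(0)=0$, and
$$|\nabla W|\le CZ^{-1}|x|^{-1/2},\qquad|W|\le CZ^{-1}|x|^{1/2}\qquad(|x|\le8b/\varepsilon).\tag{4.2}$$

Let $D(f)=\frac12\iint f(x)f(y)|x-y|^{-1}$, and let $h^{TF}_\pm\ge0$ be the positive and negative parts of $h^{TF}$. We use the known energy bound
$$E_N+\mu N\le-\operatorname{Tr}h^{TF}_--Z^{-1}D(\varrho)+C.\tag{4.3}$$
In unscaled units the error is $O(Z^2)$. The bound is proved with the smaller error $O(Z^{5/3})$ in [2, §25.4] and is quoted as (4.2) in [1]. For neutral molecules it also follows from [11].

**Lemma 6.** Every almost ground state with $n\in\{N-1,N,N+1\}$ satisfies
$$\operatorname{Tr}h_+^{TF}\gamma+\operatorname{Tr}h_-^{TF}(1-\gamma)\le C,\tag{4.4}$$
$$\|L_0\mathcal J_0f-\mathcal J_0h^{TF}f\|\le CZ^{-3/4}\|f\|\qquad(f\in H^2).\tag{4.5}$$

*Proof.* **Step 1: energy.** As in [15], the energy controls charge fluctuations. By (3.2) and (4.1), the bound (4.3) also holds with $n$ in place of $N$ on its left side.

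Let $w_1=(1-e^{-|x|})/|x|\le|x|^{-1}$. Its Fourier transform is $4\pi/(p^2(1+p^2))>0$. Let $D_1$ be $D$ with kernel $w_1$, and let $\nu=\sum_j\delta_{x_j}$. Since $w_1(0)=1$ and $(|x|^{-1}-w_1)*\varrho\le C$,
$$\sum_{i<j}\frac1{|x_i-x_j|}\ge D_1(\nu)-\frac n2\ge D_1(\nu-\varrho)+Z\sum_jU(x_j)-D(\varrho)-CZ.$$
Take the expectation in $\Psi$ and compare with (4.3). This gives (4.4) and
$$\langle\Psi,D_1(\nu-\varrho)\Psi\rangle\le CZ.\tag{4.6}$$

**Step 2: long distances.** Fix $x_0\in\mathbb R^3$ and put $\ell=Z^{1/2}$. Let $g$ be a smooth probability density at scale $\ell$, radial about $x_0$ and supported in $B(x_0,\ell)$. Put $Y=|\cdot-x_0|^{-1}-g*|\cdot|^{-1}$. By Newton's theorem,
$$0\le Y\le|\cdot-x_0|^{-1}\mathbf 1_{B(x_0,\ell)},\qquad\Delta Y\le4\pi g.$$
With $S=\sum_j Y(x_j)$ we have
$$Z\Phi(x_0)=\int(g*|\cdot|^{-1})\,d(\nu-\varrho)+S-\int Y\varrho.\tag{4.7}$$
The last integral is at most $C\ell^{1/2}=CZ^{1/4}$.

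For the first term, note that $g*|\cdot|^{-1}=w_1*(1-\Delta)g$ and $D_1((1-\Delta)g)\le C/\ell$. By Cauchy–Schwarz for $D_1$ and (4.6), this term applied to $\Psi$ has norm at most $C(Z/\ell)^{1/2}=CZ^{1/4}$.

**Step 3: short distances.** We claim that
$$S\le H_k-E_k+CZ^{1/4}\quad\text{on }\mathcal H_k,\quad k\le N+1.\tag{4.8}$$
Choose $\theta_1^2+\theta_2^2=1$, with $\theta_1=1$ on $B(x_0,\ell)$, $\theta_1$ supported in $B(x_0,2\ell)$, and $|\nabla\theta_i|\le C/\ell$. Apply IMS localization with the functions
$$\prod_{j\in I}\theta_1(x_j)\prod_{j\notin I}\theta_2(x_j),\qquad I\subset\{1,\dots,k\}.$$
The error is at most $Ck/\ell^2\le C$.

Each localized vector is antisymmetric separately in the variables in $I$ and in those outside $I$. In $H_k-S$, drop all repulsions that involve $I$. The particles outside $I$ contribute at least $E_{k-|I|}\ge E_k$. By Lieb–Thirring, those in $I$ contribute at least
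$$-C\int_{B(x_0,2\ell)}(V+Y)^{5/2}\ge-C\ell^{1/2}.$$
This proves (4.8), and so $S\le K+CZ^{1/4}$ on $\mathcal H_{n-1}$.

Hardy's inequality and (3.2) give
$$\rho*|x|^{-2}\le CZ^{1/3}\quad\text{everywhere}.\tag{4.9}$$
Hence $\int(Y^2+YV)\rho\le CZ^{1/3}$. Integration by parts gives
$$\operatorname{Re}\langle Yu,-\Delta u\rangle\ge-2\pi\int g\rho\ge-C.$$
Now (3.3) yields $\|S\Psi\|^2\le CZ^{1/3}+CZ^{1/4}\|S\Psi\|$, so $\|S\Psi\|\le CZ^{1/4}$.

By (4.7), $\sup_{x_0}\|\Phi(x_0)\Psi\|\le CZ^{-3/4}$. By (4.9), $\alpha'\le CZ^{-5/6}\|f\|$. Lemma 5 gives (4.5). ∎

**Lemma 7.** $I_N\ge\mu-CZ^{-3/4}$ and $I_{N+1}\le\mu+CZ^{-3/4}$.

*Proof.* Put $\eta_0=Z^{-3/4}$ and $\phi=V-U-\mu$. For a small constant $c_0$, (4.1) and (4.2) give $\phi\asymp\varepsilon$ and $|\nabla\phi|\le C\varepsilon^2$ on $c_0/2\le\varepsilon|y|\le3c_0$.

Let $f_{y,p}(x)=g(x-y)e^{ip\cdot x}$, with a fixed spin, where $g$ is an $L^2$-normalized smooth bump at scale $Z^{1/2}$. Define
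$$\Omega_\pm=\{(y,p):\ c_0\le\varepsilon|y|\le2c_0,\ \ \eta_0\le\pm(p^2-\phi(y))\le2\eta_0\}.$$
These sets have volume at least $cZ^{5/3}\eta_0$. On them,
$$\|(h^{TF}-p^2+\phi(y))f_{y,p}\|\le C(\varepsilon^{1/2}Z^{-1/2}+Z^{-1}+\varepsilon^2Z^{1/2})\le CZ^{-5/6}.$$
With $Q_\pm=\mathbf 1(\pm h^{TF}\ge\eta_0/2)$, it follows that on $\Omega_\pm$
$$\|(1-Q_\pm)f_{y,p}\|\le CZ^{-1/12},\qquad\|h^{TF}f_{y,p}\|\le3\eta_0.$$

Let $\Psi$ be an almost ground state. By (4.4), $\operatorname{Tr}Q_+\gamma+\operatorname{Tr}Q_-(1-\gamma)\le C/\eta_0$. Also $\int|f_{y,p}\rangle\langle f_{y,p}|\,dy\,dp\le(2\pi)^3$. Averaging over $\Omega_\pm$ therefore produces coherent states $f_\pm$ with
$$\|a(Q_+f_+)\Psi\|^2+\|a^*(Q_-f_-)\Psi\|^2\le CZ^{-5/3}\eta_0^{-2}=CZ^{-1/6}.$$
Hence $\|a^*(f_+)\Psi\|\ge\frac12$ and $\|a(f_-)\Psi\|\ge\frac12$.

On the other hand, (4.5) gives $\|L_0\mathcal J_0f_\pm\|\le C\eta_0$. So each of the two summands of $L_0$ has spectrum in $[-C\eta_0,C\eta_0]$. This implies
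$$\mu-I_n\ge-C\eta_0,\qquad\mu-I_{n+1}\le C\eta_0.$$
Use the first inequality with $n=N+1$ and the second with $n=N-1$. ∎

## 5. Proof of Theorem 1

### The Coulomb spectral measure

Let $\nu_x(I)=\mathbf 1_I(-\Delta-|\cdot|^{-1})(x,x)$ and $r=|x|$. Let $v_E$ solve
$$v''+(r^{-1}+E)v=0,\qquad v(0)=0,\quad v'(0)=1.$$
The Hostler–Pratt formula [12] expresses the Coulomb Green function through the $s$-wave. On the diagonal it gives
$$\nu_x(dE)=\frac1{4\pi}Q(r,E)\,\mathfrak m(dE),\qquad Q=v_E'^2+(r^{-1}+E)v_E^2,\tag{5.1}$$
where $\mathfrak m$ is the classical $s$-wave spectral measure:
$$\mathfrak m=\sum_{n\ge1}\frac{\delta_{e_n}}{2n^3}+\frac{\mathbf 1(E>0)\,dE}{1-e^{-\pi/\sqrt E}},\qquad e_n=-\frac1{4n^2}.$$
Since $v_0=\sqrt r\,J_1(2\sqrt r)$ and $v_0'=J_0(2\sqrt r)$, we have $Q(r,0)=4\pi\sigma(x)$. Also,
$$\mathfrak m([-s,0))=s+O(s^{3/2}),\qquad\mathfrak m((0,s))=s+O(s^{3/2})\qquad(s>0).\tag{5.2}$$

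**Lemma 8.** Let $r\le2b/\varepsilon$ and $t\ge Z^{-1}$. Then
$$\nu_x([-\tau-t,-\tau+t])\le Ct(\langle r\rangle^{-1}+t)^{1/2},\qquad\nu_x((-\infty,-\tau))\le C\langle r\rangle^{-3/2},$$
$$\nu_x((-\infty,-\tau))=\rho^H(x)-\tau\sigma(x)+O(\eta_x\langle r\rangle^{-1/2}).$$

*Proof.* For any real solution $v$, the corresponding $Q$ satisfies $Q'=-v^2/r^2\le0$. In particular $Q(r,E)\le Q(0,E)=1$.

For $r\ge1$ and $Er\ge-\frac12$, put $k=(r^{-1}+E)^{1/2}$ and $\theta=(2r^2k^3)^{-1}$. Direct differentiation gives
$$(Q/k-\theta vv')'=-\theta'vv'.$$
Moreover $|vv'|\le Q/(2k)$, $\theta\le\sqrt{2/r}$ and $|\theta'|\le Cr^{-3/2}$. So for every nonzero real solution,
$$\frac{Q(r)}{k(r)}=\frac{Q(r_1)}{k(r_1)}\exp O(r_1^{-1/2})\qquad(1\le r_1\le r,\ \ Er\ge-\tfrac12).\tag{5.3}$$

The density $Q(r,e_n)/(8\pi n^3)$ of the $n$-th shell is decreasing and has integral $n^2$. Hence $Q(r,e_n)\le Cn^5r^{-3}$. For $r\ge1$, use this when $e_nr<-\frac12$, and use (5.3) with $r_1=1$ otherwise. We obtain, for all $r$,
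$$Q(r,E)\le C\Big(\frac{\langle r\rangle^{-1}+E_+}{1+E_+}\Big)^{1/2}\qquad(E\in\operatorname{supp}\mathfrak m).\tag{5.4}$$
With (5.2) and $|\tau|^{3/2}\le CZ^{-1}$, this gives the first assertion. Summing the two bounds on the shells gives $\rho^H\le C\langle r\rangle^{-3/2}$, and then the second assertion follows from (5.4).

Next we show that for $E\in\operatorname{supp}\mathfrak m$ with $|E|\le C\varepsilon$,
$$|Q(r,E)-Q(r,0)|\le C\langle r\rangle^{-1/2}\big(|E|r+|E|^{1/4}\big).\tag{5.5}$$
If $|E|r>\frac12$, this follows from (5.4). So let $|E|r\le\frac12$. Then (5.4) gives $|v_E(s)|\le C\langle s\rangle^{1/4}$ for $s\le r$.

By (5.3) and monotonicity, every zero-energy solution satisfies $Q(r)\le C(\langle s\rangle/\langle r\rangle)^{1/2}Q(s)$ for $s\le r$. The difference $y=v_E-v_0$ solves $y''+y/r=-Ev_E$ with zero initial data. Variation of constants gives
$$(y'^2+y^2/r)^{1/2}\le C|E|\langle r\rangle^{5/4},\qquad\text{hence}\qquad|Q(r,E)-Q(r,0)|\le C|E|\langle r\rangle.$$
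This proves (5.5) for $r\le r_1:=|E|^{-1/2}$. For $r>r_1$, apply (5.3) from $r_1$ to $r$ at both energies. The two functions $k$ differ there by a factor $1+O(|E|r)$, so (5.5) follows.

Integrate (5.5) against $\mathfrak m$ between $-\tau$ and $0$, and use (5.2). The error is at most
$$C\langle r\rangle^{-1/2}(\varepsilon^2r+\varepsilon^{5/4})\le C\langle r\rangle^{-1/2}\eta_x.\qquad∎$$

### Proof of the theorem

Let $\Psi$ be a ground state of $H_N$, and fix $|x|\le b/\varepsilon$. Put
$$R=\max(Z^{1/2},4|x|),\qquad\eta=C_1Z^{-1}R^{1/2}\asymp\eta_x,\qquad\Lambda=\langle x\rangle^{-1}+\eta\asymp\langle x\rangle^{-1},$$
where $C_1$ is a large constant. Choose a smooth partition $\chi_1^2+\chi_2^2=1$ at scale $R$, with $\chi_1=1$ on $B_R$ and $\operatorname{supp}\chi_1\subset B_{2R}$. Define
$$h=-\Delta-|\cdot|^{-1}+\tau,\qquad\mathcal Jf=\mathcal J_0\chi_1f\oplus\chi_2f,\qquad L=L_0\oplus h,\qquad\Pi=1\oplus0\oplus P.$$
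The map $\mathcal J$ is an isometry. By Lemma 7, $L$ and $\Pi$ satisfy the hypotheses of Lemma 4.

Let $f$ be a smooth probability density supported very near $x$, times a fixed spin state. Minkowski's inequality, Lemma 8 and a dyadic sum over energies give
$$\|Pf\|\le C\Lambda^{3/4},\qquad\|\psi_t\|\le C|t|^{-1/2}(\Lambda+|t|)^{1/4}\quad(|t|\ge\eta).$$

It remains to bound $\mathcal R\psi_t$. Let $\theta$ be a cutoff at scale $R$ that vanishes on $B_{R/2}$ and equals $1$ outside $B_R$. Since $\theta f=0$, we have $\operatorname{Re}\langle\theta^2\psi_t,h\psi_t\rangle=0$. Therefore, uniformly in $t$,
$$\|\nabla(\theta\psi_t)\|^2=\int\big(|\nabla\theta|^2+\theta^2(|y|^{-1}-\tau)\big)|\psi_t|^2dy\le CR^{-1}\|\psi_t\|^2.$$
It follows that $\|[\Delta,\chi_i]\psi_t\|\le CR^{-3/2}\|\psi_t\|$. With (4.2) and (4.5),
$$\|\mathcal R\psi_t\|\le C\big(R^{-3/2}+Z^{-1}R^{1/2}+Z^{-3/4}\big)\|\psi_t\|\le\eta\|\psi_t\|.$$

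Apply Lemma 4 to $f/C$. Since $\chi_2f=0$, we obtain
$$\big|\|a(f)\Psi\|^2-\|Pf\|^2\big|\le C\eta\Lambda^{1/2}\log(2\Lambda/\eta).$$
Now let $f\to\delta_x$ in $H^{-2}$. The vector-valued function $u$ lies in $H^2(\mathbb R^3)$, so it is continuous. The projection $P$ is bounded from $H^{-2}$ to $L^2$. Summing over spin gives the same bound for $|\rho(x)-q\nu_x((-\infty,-\tau))|$. The last assertion of Lemma 8 finishes the proof. ∎

*Proof of Corollary 2.* With $\xi=\varepsilon|x|$, the error in Theorem 1 is at most
$$C\varepsilon\langle x\rangle^{-1/2}\big(Z^{-1/12}\log Z+\xi^{1/2}\log(2+1/\xi)\big).$$
This gives (a).

For an atom, $\varrho$ is radial, so $U\le U(0)$ and $\varrho\ge c(|x|^{-1}-\tau)_+^{3/2}$. Integration gives $N\ge c\tau^{-3/2}$, that is, $\tau\ge c\varepsilon$. This proves (b).

Part (c) follows from $\rho^H(0)=\zeta(3)/(8\pi)$ and $\sigma(0)=1/(4\pi)$. ∎

## 6. Relativistic one-body estimates

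From now on $T=T_\beta$ and $h=T-|x|^{-1}$. Constants may also depend on $\beta_0$ and $\kappa$. We may assume $\kappa\le1$. Put
$$s=1-\kappa/80,\qquad\omega(p)=(1+p^2)^{s/2}-1\asymp\min(p^2,|p|^s),\qquad\phi_r(x)=(1+|x|^2/r^2)^{-1}.$$

### Localization

The quadratic forms of $T$ and of $\omega(p)$ both have the standard representation
$$\tfrac12\iint\mathcal K(x-y)|f(x)-f(y)|^2,\qquad0\le\mathcal K(z)\le C|z|^{-4}e^{-c|z|}.$$
For bounded real Lipschitz $\theta$, expanding the square gives
$$\big|\langle\theta f,T\theta f\rangle-\operatorname{Re}\langle\theta^2f,Tf\rangle\big|\le\int e_\theta|f|^2,\qquad e_\theta(x)=\tfrac12\int\mathcal K(x-y)(\theta(x)-\theta(y))^2dy.\tag{6.1}$$
The same holds for $\omega(p)$. The error is bounded, so such multipliers preserve the form domains of $h$ and $h^V$, and (6.1) extends to these forms.

For $r\ge1$ we have $|\phi_r(x)-\phi_r(x+z)|\le Cr^{-1}\phi_r(x)|z|\langle z\rangle^2$. Hence $e_{\phi_r}\le Cr^{-2}\phi_r^2$.

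Since the symbol of $T$ is Lipschitz, a smooth cutoff $\chi$ at scale $R$ satisfies $\|[T,\chi]\|\le C/R$. In particular, such cutoffs preserve operator domains.

### Coercivity

We use the following inequality of Solovej, Sørensen and Spitzer [13], valid for $0<s<1$:
$$|p|-\frac2{\pi|x|}\ge c_s|p|^s-C_s.\tag{6.2}$$
Localize to balls of radius $2$ about the nuclei and to the region at distance at least $1$ from them. In the balls use $T\ge\beta^{-1}|p|-C$ and (6.2). Outside use $T\ge c\,\omega(p)$. Then undo the localization for $\omega(p)$. The errors in (6.1) decay exponentially away from the nuclei, so
$$h^V\ge c\,\omega(p)-C\sum_m\langle x-y_m\rangle^{-1},\qquad h\ge c\,\omega(p)-C\langle x\rangle^{-1}.\tag{6.3}$$

For $a>0$, $y\in\mathbb R^3$ and $k\le N+1$ we have, on $\mathcal H_k$,
$$\sum_j\langle x_j-y\rangle^{-1}\le a\sum_j\omega(p_j)+C_aZ^{1/3}.\tag{6.4}$$
Indeed, distances above $1/\varepsilon$ contribute at most $k\varepsilon$. Let $G\le1$ be the rest of the potential, and let $P_<=\mathbf 1(a\omega(p)\le2)$. Then
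$$a\omega(p)-G\ge P_<(c_ap^2-2G)P_<.$$
Lieb–Thirring applies, and $\int G^{5/2}\le CZ^{1/3}$. This proves (6.4). Together, (6.3) and (6.4) prove (3.1).

### Two further inequalities

For $0<a<3/2$, Hardy's inequality shows that $|x_1-x_2|^{-a}|p_j|^{-a}$ is bounded for $j=1,2$. Interpolating between the two gives
$$|x_1-x_2|^{-2a}\le C|p_1|^a|p_2|^a.\tag{6.5}$$

Next, for $r\ge1$ and $G\in H^3(\mathbb R)$,
$$\|\phi_rG(h)f\|\le C\|G\|_{H^3}\|\phi_rf\|.\tag{6.6}$$
To see this, note that $[T,x_j]$ and $[[T,x_j],x_j]$ are bounded. Two applications of Duhamel's formula give $\|\phi_r^{-1}e^{ith}\phi_r\|\le C(1+t^2)$. This computation is made first for
$$h^{(n)}=T-\min(|x|^{-1},n),$$
and $h^{(n)}\to h$ in the strong resolvent sense by monotone convergence of forms. Taking adjoints and using $\int(1+t^2)|\hat G(t)|\,dt\le C\|G\|_{H^3}$ gives (6.6).

### Local density of states

**Lemma 9.** For $r\ge1$ and $0<t\le2$:

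(a) $\operatorname{Tr}\phi_r\mathbf 1(h\le t)\phi_r\le Cr^3(r^{-1}+t)^{3/2}$;

(b) $\operatorname{Tr}\phi_r\mathbf 1(|h|\le t)\phi_r\le Cr^3\,t\,(r^{-1}+t)^{1/2}$.

*Proof.* Let $\Gamma$ be either projection and put $\mathcal N(r)=\operatorname{Tr}\phi_r\Gamma\phi_r$. Let $\mathcal B(r)$ be the corresponding right side without $C$.

**Step 1: a momentum cutoff.** Let $F=\phi_r(x)(1+p^2/k^2)^{-1}$, where $k\le C(r^{-1}+t)^{1/2}$. We claim that
$$\operatorname{Tr}F^*\Gamma F\le C\mathcal B(r).\tag{6.7}$$
For (a), this follows from $\|F\|_2^2\le Cr^3k^3$, where $\|\cdot\|_2$ is the Hilbert–Schmidt norm.

For (b) we use complex dilation; compare [16]. With $m_\beta=\beta^{-2}/2$ and $\operatorname{Re}z>0$, put
$$T^z=\frac{\beta^{-2}p^2}{(\beta^{-2}p^2+z^2m_\beta^2)^{1/2}+zm_\beta},\qquad F_z=\Big(1+\frac{z^2|x|^2}{r^2}\Big)^{-1}\Big(1+\frac{p^2}{z^2k^2}\Big)^{-1}.$$
The family $T^z-T$ is bounded and analytic in $z$. So
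$$\mathcal T_z=h+(T^z-T)-itz$$
has domain $D(h)$, even at critical coupling. For $0\le\arg z<\pi/2$ its imaginary part is at most $-t\operatorname{Re}z$, so it is invertible. In this sector,
$$\operatorname{Tr}F^*(h-it)^{-1}F=z\operatorname{Tr}(F_{\bar z})^*\mathcal T_z^{-1}F_z.$$
For real $z$ this identity is a unitary dilation, and it extends by analyticity.

Take $z=e^{i\pi/4}$. Then $-\operatorname{Im}\mathcal T_z\ge c\Theta$, where $\Theta=p^2/(1+p^2)$. Hence $\|\Theta^{1/2}\mathcal T_z^{-1}\Theta^{1/2}\|\le C$. In momentum space,
$$\|\Theta^{-1/2}F_z\|_2^2\le Cr^3\sup_{p'}\int\frac{1+|p+p'|^{-2}}{(1+p^2/k^2)^2}\,dp\le Cr^3k,$$
and likewise for $\bar z$. Since $\Gamma\le2t\operatorname{Im}(h-it)^{-1}$, we get (6.7).

**Step 2: removing the cutoff.** Assume for now that $\mathcal N$ is finite. The inequality $1\le4(1+p^2/k^2)^{-2}+\omega(p)/\omega(k)$ gives
$$\mathcal N(r)\le4\operatorname{Tr}F^*\Gamma F+\omega(k)^{-1}\operatorname{Tr}\omega(p)\phi_r\Gamma\phi_r.$$
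By (6.1), $\operatorname{Tr}h\phi_r\Gamma\phi_r\le(t+Cr^{-2})\mathcal N(r)$. Now use (6.3) and
$$\langle x\rangle^{-1}\phi_r^2\le C\sum_{1\le2^j\le r}2^{-j}\phi_{2^j}^2.$$
Fix $r_0$ and let $\mathcal N_*=\sup_{1\le r\le r_0}\mathcal N(r)/\mathcal B(r)$. The function $r^{-3/2}\mathcal B(r)$ is nondecreasing, so the dyadic sum is controlled by a geometric series. For $r\le r_0$ we get
$$\operatorname{Tr}\omega(p)\phi_r\Gamma\phi_r\le C_2(r^{-1}+t)\,\mathcal N_*\mathcal B(r),$$
with $C_2$ independent of $k$ and $r_0$. Choose $k$ so that $\omega(k)=2C_2(r^{-1}+t)$. This choice is allowed in Step 1. It gives $\mathcal N_*\le C+\mathcal N_*/2$, as required.

**Step 3: finiteness.** The operator $h^{(n)}$ has a bounded heat kernel, so its traces are finite. It also satisfies (6.3). The argument above therefore proves (a) for $h^{(n)}$, uniformly in $n$ and for $t\le3$.

Insert a continuous function between $\mathbf 1_{(-\infty,t]}$ and $\mathbf 1_{(-\infty,t+1/r]}$. Strong resolvent convergence and Fatou's lemma give (a) for $h$. This in turn supplies the finiteness needed for (b). ∎

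## 7. Proof of Theorem 3

Put
$$\delta=Z^{-20},\qquad w(x)=(|x|+\delta)^{-1},\qquad\lambda=\delta^{s-1}=Z^{\kappa/4}.$$

**Step 1: reduction to a bounded interaction.** Let $H^\delta$ be $H_N$ with pair interaction $Z^{-1}w$, and let $E^\delta$ be the bottom of its spectrum. Take a normalized $\Xi$ in its spectral subspace for $[E^\delta,E^\delta+Z^{-7}]$.

Let $H^0=\sum_jh_j^V$, acting without symmetry restriction. Its semigroup preserves positivity, so Trotter's formula gives
$$|\Xi|\le e^{-H^0/N}\,|e^{H^\delta/N}\Xi|,\qquad\text{where }\ \|e^{H^\delta/N}\Xi\|\le C.$$
By (6.3) and (6.5), $|x_1-x_2|^{-3/2}\le C(h_1^V+C)(h_2^V+C)$. The spectral theorem then gives
$$\langle\Xi,|x_1-x_2|^{-3/2}\Xi\rangle\le CN^2.$$
Since $0\le|x|^{-1}-w\le\delta^{1/2}|x|^{-3/2}$, using $\Xi$ as a trial state gives $E_N\le E^\delta+CZ^{-7}$.

A ground state $\Psi$ of $H_N$ thus satisfies $\langle\Psi,(H^\delta-E^\delta)\Psi\rangle\le CZ^{-7}$. Project it onto $\{H^\delta\le E^\delta+Z^{-2}\}$ and normalize. This changes $\Psi$ by $O(Z^{-5/2})$ in norm, and hence changes $\rho$ by $O(Z^{-3/2})$ in $L^1$.

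We may therefore assume that the interaction is $v=Z^{-1}w$ and that $\Psi$ is an almost ground state. We use Section 3 with $U=0$ and $\mu=0$.

**Step 2: the field.** We have $w\le\lambda|x|^{-s}$. Hardy's inequalities, applied separately to low and high momenta, give $|x|^{-s}\mathbf 1_{B_1}\le C\omega(p)$. Together with (6.4) and (3.1), this shows that for every $x$,
$$0\le Z\Phi(x)\le C\lambda(K+Z^{1/3})\quad\text{on }\mathcal H_{N-1}.\tag{7.1}$$

Splitting the integral in (6.1) at $|x-y|=(|x|+\delta)/2$ gives $e_{\sqrt w}\le Cw^2$. Since $h^V\ge-C$, the function $Y=w(\cdot-x)$ satisfies
$$\operatorname{Re}\langle Yu,h^Vu\rangle\ge-C\int(Y+Y^2)\rho.$$
Now (3.3) and (7.1) give
$$Z^2\|\Phi(x)\Psi\|^2\le C\lambda^2Z^{2/3}+C\lambda\,(w^2*\rho)(x).$$

Because $|p|^s\le C\varepsilon^{s/2}(1+\omega(p)/\varepsilon)$, (3.2) implies
$$\operatorname{Tr}|p|^s\gamma\le CZ^{1-s/3}\le C\lambda Z^{2/3}.$$
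By (6.5), it follows that $\int|f|^2(w^2*\rho)\le C\lambda^3Z^{2/3}\langle f,|p|^sf\rangle$. So the quantities in Lemma 5 satisfy
$$\alpha+\alpha'\le C\lambda^2\varepsilon\,\|(1+\omega(p))^{1/2}f\|.\tag{7.2}$$

**Step 3: low energies.** Take $\chi_1,\chi_2$ as in Section 5, now with $R=4b/\varepsilon$. Define
$$\mathcal Jf=\mathcal J_0\chi_1f\oplus\chi_2f,\qquad L=L_0\oplus T,\qquad\Pi=1\oplus0\oplus0,$$
$$\eta=C_1\lambda^2\varepsilon,\qquad\Lambda=r^{-1}+\eta,$$
with $C_1$ large. By (3.2), $L$ and $\Pi$ satisfy the hypotheses of Lemma 4.

The operators $[T,\chi_i]$, $(V-|x|^{-1})\chi_1$ and $|x|^{-1}\chi_2$ have norm $O(\varepsilon)$. Replacing $f$ by $\chi_1f$ does not increase $\alpha$ or $\alpha'$. So Lemma 5, (7.2) and (6.3) give
$$\|\mathcal Rf\|\le\eta\|f\|\qquad\text{for }f\in\operatorname{ran}\mathbf 1(h\le2).$$

Let $0\le\varphi\le1$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For a measurable set $X\subset B_r$, put $F=\varphi(h)\mathbf 1_X$. Lemma 9 and a dyadic sum give
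$$\|PF\|_2^2\le Cr^3\Lambda^{3/2},\qquad\|(h-it)^{-1}F\|_2^2\le Cr^3|t|^{-1}(\Lambda+|t|)^{1/2}.$$
Apply Lemma 4 to the vector $r^{-3/2}F/C$ in the space of Hilbert–Schmidt operators, with all operators acting on the left. Write $\tilde u=\chi_1u$. Then
$$\|\Pi\mathcal JF\|_2=\|\mathbf 1_X\varphi(h)\tilde u\|,\qquad\|PF\|_2^2=q\int_X\rho^H.$$
Since $\Lambda\le C\lambda^2/r$ and $\log Z\le C\lambda$, we obtain
$$\Big|\|\mathbf 1_X\varphi(h)\tilde u\|^2-q\int_X\rho^H\Big|\le C\lambda^4\varepsilon r^{5/2}.\tag{7.3}$$

**Step 4: high energies.** For $k\ge0$, the function $G_k(e)=(1-\varphi(e))/(e+k)$ satisfies $\|G_k\|_{H^3}\le C(1+k)^{-1/2}$. The operator $K$ acts on the other particles, so it commutes with $h$ and $\phi_r$. By (6.6) and the spectral theorem for $K$,
$$\mathcal D:=\|\phi_r(1-\varphi(h))\tilde u\|\le C\|\phi_r(1+K)^{-1/2}(h+K)\tilde u\|.$$
The almost ground state equation gives
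$$(h+K)\tilde u=-\Phi\tilde u+(V-|x|^{-1})\tilde u+[T,\chi_1]u+O_{L^2}(Z^{-3/2}).$$
We estimate the contributions of the first three terms.

- Put $\mathcal M=1+Z^{-1/3}K\le1+K$. By (7.1), $\|\mathcal M^{-1/2}\Phi(x)\mathcal M^{-1/2}\|\le C\lambda\varepsilon$. By (3.2), the first term therefore contributes at most $C\lambda\varepsilon(\|\phi_r\tilde u\|+1)$.
- The second term contributes at most $C\varepsilon\|\phi_r\tilde u\|$.
- For the third term, $\phi_r\le C(r\varepsilon)^2$ outside $B_{R/2}$. The kernel bound gives $\|\mathbf 1_{B_{R/2}}[T,\chi_1]\|\le Ce^{-cR}$. So the contribution is at most $C\varepsilon^3r^2\sqrt N\le C\varepsilon r^{3/2}$.

Since $\chi_1\gamma\chi_1\le1$, Lemma 9(a) gives
$$\|\phi_r\tilde u\|\le\mathcal D+\|\phi_r\varphi(h)\|_2\le\mathcal D+Cr^{3/2}.$$
Thus $\mathcal D\le C\lambda\varepsilon(\mathcal D+r^{3/2})$. As $\lambda\varepsilon\to0$, we conclude that $\mathcal D\le C\lambda\varepsilon r^{3/2}$.

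**Step 5: conclusion.** By (7.3) and Lemma 9(a), $\|\mathbf 1_X\varphi(h)\tilde u\|\le C\lambda^2r^{3/4}$. We have $\int_X\rho=\|\mathbf 1_X\tilde u\|^2$ and $\mathbf 1_X\le2\phi_r$. Therefore
$$\Big|\int_X(\rho-q\rho^H)\Big|\le C\big(\lambda^4\varepsilon r^{5/2}+\lambda^2r^{3/4}\mathcal D+\mathcal D^2\big)\le CZ^{\kappa}\varepsilon r^{5/2}.$$
Apply this to the two subsets of $B_r$ on which $\rho-q\rho^H$ is positive and negative. ∎
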